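# Hilbert's fourteenth problem for linear representations: the classification of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an affine algebraic group over an arbitrary field $k$. We prove that $k[V]^H$ is finitely generated for every finite-dimensional representation $V$ if and only if the geometric unipotent radical of $H$ has dimension at most one. The proof transports Nagata's counterexample along anti-affine torsors over the complement of the Segre threefold in $\mathbb P^5$.

## 1. Introduction

The invariant-theoretic form of Hilbert's fourteenth problem asks whether $k[V]^H$ is finitely generated for a linear representation $V$ of an algebraic group $H$. We determine the groups for which the answer is always yes.

### Previous results

The answer is yes for reductive groups, by Hilbert, Nagata [N2] and Haboush [Ha]. Popov [Po] showed that these are the only groups with finitely generated invariants on *all affine varieties*. For linear representations the class is larger. It contains $\mathbb G_a$, by Weitzenböck [We] in characteristic zero and by Bunnett [Bu] (November 2026) in general.

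Nagata [N1] found a counterexample for $\mathbb G_a^{13}$. Mukai [Mu] found one for $\mathbb G_a^3$, and Totaro [To] realized it over every field. Mukai and Freudenburg [Fr] asked about $\mathbb G_a^2$. Tevelev [Te] (December 2026) settled that case over $\mathbb C$ with a seven-dimensional counterexample. This also covers the complex unipotent groups of dimension at least two, since they surject onto $\mathbb G_a^2$.

These results leave two gaps.

* A counterexample for the unipotent radical need not extend to the whole group. So they do not decide groups such as $\mathbb G_a^n\rtimes GL_n$ or parabolic subgroups in general, even over $\mathbb C$.
* In positive characteristic they do not decide $\mathbb G_a^2$. There are also unipotent groups of every dimension, such as the Witt groups, with no quotient $\mathbb G_a^2$.

### New results

For an affine group scheme $H$ of finite type over $k$, let $u(H)$ be the dimension of the unipotent radical of $(H_{\bar k})_{\rm red}$.

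**Theorem 1.1.** *Let $k$ be any field and $H$ an affine group scheme of finite type over $k$. The following are equivalent.*

1. *$k[V]^H$ is finitely generated for every finite-dimensional representation $V$ of $H$.*
2. *$u(H)\le 1$.*

The implication (2)⇒(1) follows quickly from the results above. The new content is (1)⇒(2). Its proof uses Nagata's example, but not those of Mukai, Totaro or Tevelev. The representations it produces are large, and we do not try to minimize them.

**Corollary 1.2.** *Over every field, every unipotent group of dimension at least two has a representation whose invariant ring is not finitely generated. In particular this holds for $\mathbb G_a^2$ over $\mathbb F_p$.*

**Corollary 1.3.** *Every flag variety $X=G/P$ of dimension at least two over an algebraically closed field, for example $\mathbb P^2$, carries a homogeneous vector bundle $\mathcal E$ such that $\bigoplus_{m\ge0}H^0(X,\operatorname{Sym}^m\mathcal E)$ is not finitely generated.*

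### Method

The key idea comes from Liu and Wang [LW]. The universal vector extension of a complex abelian variety is *anti-affine*: it has only constant regular functions [Br1]. Every morphism from it to a representation is therefore constant. Liu and Wang use this to turn a Nagata-type invariant ring into a generalized canonical ring.

We replace the abelian variety by
$$Y=\mathbb P^5\smallsetminus(\mathbb P^1\times\mathbb P^2)=(PGL_3\times PGL_2)/\operatorname{Aff}_2,\qquad \operatorname{Aff}_2=\mathbb G_a^2\rtimes GL_2 .$$
This variety has many anti-affine torsors under vector groups, in every characteristic. They turn Nagata's ring into a counterexample for the stabilizer $\operatorname{Aff}_2$ (Sections 4 and 5). A transfer principle (Section 3) then carries that counterexample to every group with $u(H)\ge2$ (Section 6).

Anti-affine homogeneous spaces are the subject of Bien and Borel's theory of epimorphic subgroups [BB, Br2]. The use of $SL_2$ in Section 6 is modelled on their constructions.

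## 2. Conventions and quoted results

In Sections 2–6, $k$ is algebraically closed of characteristic $p\ge0$, and groups are smooth and affine. Modules are rational, and a *representation* is a finite-dimensional module. A *$G$-algebra* is a commutative $k$-algebra on which $G$ acts rationally.

We regard vector spaces as additive groups. Put $\operatorname{Aff}(W)=W\rtimes GL(W)$, with product $(w,g)(w',g')=(w+gw',gg')$, and $\operatorname{Aff}_n=\operatorname{Aff}(k^n)$.

Call $H$ **bad** if $k[V]^H$ is not finitely generated for some representation $V$. A group with a bad quotient is bad. If $V$ is a direct summand of $V'$, then $k[V]^H$ is a quotient of $k[V']^H$.

We use the following known results.

**(F1)** If $G^0$ is reductive and $A$ is a finitely generated $G$-algebra, then $A^G$ is finitely generated [N2, Ha].

**(F2)** Let $K$ be a field of any characteristic, and let $a_{ij}\in K$ ($1\le i\le3$, $1\le j\le16$) be algebraically independent over the prime field. Let
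$$N'=\Big\{t\in\mathbb G_{a,K}^{16}:\ \sum_j a_{ij}t_j=0\ \text{ for } i=1,2,3\Big\}$$
act on $\mathbb A^{32}_K$ by $(x_j,y_j)\mapsto(x_j,y_j+t_jx_j)$. Then $K[x,y]^{N'}$ is not finitely generated over $K$ [N1].

**(F3)** Let $L$ be connected reductive. In a simple $L$-module, the vectors fixed by the unipotent radical of a Borel subgroup form a line [Ja, II.2]. For a dominant weight $\mu$, the induced module $H^0(\mu)$ satisfies $H^i(L,H^0(\mu))=0$ for $i>0$ [Ja, II.4.13]. This applies to one-dimensional $L$-modules, and to the $PGL_2$-modules $\operatorname{Sym}^{2n}(k^2)\otimes\det^{-n}$.

**(F4)** Torsors under a finite-dimensional vector space $M$ over a variety $Y$ are classified by $H^1(Y,\mathcal O_Y)\otimes M$. In particular they are trivial when $Y$ is affine. We call the linear map $M^*\to H^1(Y,\mathcal O_Y)$ attached to a torsor its *classifying map*.

## 3. A transfer principle

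**Definition 3.1.** Let $H\to G$ be a homomorphism and $U\subset G$ a closed subgroup. We say that $H$ **controls** $U$ if for every $G$-algebra $A$ there is a homomorphism of $A^G$-algebras $A^H\to A^U$.

For example, $H$ controls every closed subgroup of its image. Control is preserved by shrinking $U$. It is also preserved by composing with a homomorphism $G\to G'$ and replacing $U$ by its image.

**Proposition 3.2.** *Let $N=N_1\oplus\dots\oplus N_r$ be a finite-dimensional vector space. Suppose that $\prod_j\operatorname{Aff}(N_j)$ has a representation $V$ for which $R=k[V]^N$ is not finitely generated.*

*Let $H\to G=\prod_j\operatorname{Aff}(W_j)$ be a homomorphism. Suppose that $H$ controls a translation group $U=\bigoplus_j U_j$, where $U_j\subset W_j$ is a linear subspace of dimension $\dim N_j$. Then $H$ is bad.*

*Proof.* Put $W=\bigoplus W_j$ and $G_0=\prod GL(W_j)$. Choose linear maps $\alpha:N\to W$ and $\beta:W\to N$ that respect the summands and satisfy $\alpha(N)=U$ and $\beta\alpha=\mathrm{id}$. Write $\tau(n)$ for the action of $n\in N$ on $V$.

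*Step 1: extending $V$ to a representation of $G$.* We use a standard construction with polynomial functors. Twisting $V$ by a power of $\prod_j\det_{N_j}$ does not change $R$. So we may assume that the action of $\prod GL(N_j)$ extends to a polynomial action of the monoid $\Lambda=\prod\operatorname{End}(N_j)$. By density,
$$g\,\tau(n)=\tau(gn)\,g\qquad(g\in\Lambda,\ n\in N).\tag{3.1}$$
Put $\Phi=\bigoplus\operatorname{Hom}(W_j,N_j)$. Let $\widetilde V$ be the space of polynomial maps $f:\Phi\to V$ such that $f(g\phi)=g f(\phi)$ for all $g\in\Lambda$. Taking $g$ scalar bounds the degree of $f$, so $\widetilde V$ is finite-dimensional.

For $w\in W$ and $l\in G_0$ define
$$(wf)(\phi)=\tau(\phi w)f(\phi),\qquad (lf)(\phi)=f(\phi l).$$
By (3.1) these operations preserve $\widetilde V$. They satisfy $l(wf)=(lw)(lf)$, so $\widetilde V$ is a representation of $G$.

Define linear maps $\iota:V\to\widetilde V$ and $\pi:\widetilde V\to V$ by
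$$\iota(v)(\phi)=(\phi\alpha)v,\qquad \pi(f)=f(\beta).$$
Using (3.1) again, we get
$$\pi\iota=\mathrm{id},\qquad \iota(\tau(n)v)=\alpha(n)\,\iota(v),\qquad \pi(wf)=\tau(\beta w)\,\pi(f).\tag{3.2}$$

*Step 2: a surjection onto $R$.* Let $G$ act on $G_0$ by left multiplication through $G\to G_0$, and put $A=k[G_0\times\widetilde V]$.

For $\varphi\in R$, the function $(l,f)\mapsto\varphi(\pi(l^{-1}f))$ is $G$-invariant, because $\varphi\circ\pi$ is $W$-invariant by (3.2). This defines an algebra homomorphism $R\to A^G$. Also by (3.2), restriction along $v\mapsto(1,\iota(v))$ defines an algebra homomorphism $A^U\to R$.

Since $H$ controls $U$, we obtain algebra homomorphisms
$$R\to A^G\subset A^H\to A^U\to R.$$
Their composite is the identity. So $A^H$ surjects onto $R$ and is not finitely generated.

*Step 3: returning to a linear representation.* Put
$$V^\sharp=\bigoplus_j\operatorname{End}(W_j)\oplus k\oplus\widetilde V.$$
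Here $G$ acts through $G_0$ by left multiplication on $\operatorname{End}(W_j)$, and by $\prod_j\det_{W_j}^{-1}$ on $k$. The function $\delta((x_j),t,f)=t\prod_j\det x_j$ is $G$-invariant, and $k[V^\sharp][\delta^{-1}]=A[\delta^{\pm1}]$ is a Laurent polynomial ring over $A$. Hence
$$k[V^\sharp]^H[\delta^{-1}]=A^H[\delta^{\pm1}].$$
The right side surjects onto $A^H$. Therefore $k[V^\sharp]^H$ is not finitely generated. ∎

To apply this, we make Nagata's example equivariant for a full torus by turning its coefficients into variables.

**Lemma 3.3.** *The group $(\operatorname{Aff}_1)^{16}=\mathbb G_a^{16}\rtimes\mathbb G_m^{16}$ has a representation $V$ for which $k[V]^{\mathbb G_a^{16}}$ is not finitely generated.*

*Proof.* Let $V$ have coordinates $x_j,y_j,a_{ij},z_i$, with $1\le i\le3$ and $1\le j\le16$. Let $t\in\mathbb G_a^{16}$ act on points by
$$y_j\mapsto y_j+t_jx_j,\qquad z_i\mapsto z_i+\sum_ja_{ij}t_j.$$
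Let $\lambda\in\mathbb G_m^{16}$ act by $y_j\mapsto\lambda_jy_j$ and $a_{ij}\mapsto\lambda_j^{-1}a_{ij}$. In both cases the other coordinates are fixed. Conjugation by $\lambda$ takes $t$ to $(\lambda_jt_j)_j$, so this is a linear representation of $(\operatorname{Aff}_1)^{16}$.

Put $K=k(a_{ij})$. The $a_{ij}$ are invariant, so
$$k[V]^{\mathbb G_a^{16}}\otimes_{k[a]}K=K[x,y,z]^{\mathbb G_{a,K}^{16}}.$$
Write $\mathbb G_{a,K}^{16}=N'\oplus N''$, with $N'$ as in (F2) and $N''$ a linear complement. The group $N''$ acts simply transitively on the $z$-space. Restriction to $z=0$ therefore identifies the ring above with $K[x,y]^{N'}$. Now apply (F2). ∎

## 4. Anti-affine torsors

Let $Y$ be a variety. If $p>0$, let $F$ be the $p$-linear endomorphism of $H^1(Y,\mathcal O_Y)$ induced by $f\mapsto f^p$.

Call a finite-dimensional subspace $E\subset H^1(Y,\mathcal O_Y)$ **free** if either $p=0$, or $p>0$ and the following holds: every $F^b$ is injective on $E$, and the sum $\sum_{b\ge0}F^bE$ is direct.

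The next lemma is the analogue of the anti-affineness of universal vector extensions [Br1, Proposition 2.3].

**Lemma 4.1.** *Assume $\mathcal O(Y)=k$. Let $P\to Y$ be a torsor under a vector space $M$, and suppose that its classifying map $\theta$ has free image. Then the subspace $M'=(\ker\theta)^\perp\subset M$ acts trivially on $\mathcal O(P)$.*

*Proof.* The class of $P$ lies in $H^1(Y,\mathcal O_Y)\otimes M'$. Writing $M=M'\oplus M''$, we get $P\cong P'\times M''$. Here $P'$ is an $M'$-torsor whose classifying map $\theta'$ is injective and has the same image as $\theta$. It suffices to show that $\mathcal O(P')=k$.

Suppose not. Since $M'$ is unipotent, the module $\mathcal O(P')/k$ has a nonzero fixed vector. So there is a nonconstant $f\in\mathcal O(P')$ with
$$f(mx)=f(x)+a(m)\qquad(m\in M',\ x\in P')$$
for some homomorphism $a:M'\to\mathbb G_a$. We have $a\ne0$, because $\mathcal O(P')^{M'}=\mathcal O(Y)=k$. The function $f$ trivializes the pushed-out torsor $a_*P'$.

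In linear coordinates $t_i$ on $M'$, write $a=\sum c_{i,b}\,t_i^{p^b}$. (If $p=0$, there are only linear terms.) The class of $a_*P'$ is $\sum c_{i,b}F^b\theta'(t_i)$. This is nonzero by freeness, a contradiction. ∎

**Lemma 4.2.** *Let $Y=S/H$ with $S$ connected, and let $e\in H^1(Y,\mathcal O_Y)$. There are a representation $M$ of $S$ and a homomorphism*
$$H\to M\rtimes S,\qquad h\mapsto(c(h),h),$$
*such that the classifying map of the $M$-torsor $(M\rtimes S)/H\to Y$ has image equal to the span of $S\cdot e$.*

*Proof.* Let $T\to Y$ be the $\mathbb G_a$-torsor with class $e$. Since $S$ is affine, the map $S\to Y$ lifts to a morphism $\sigma:S\to T$. Define $c(h)\in k[S]$ by
$$\sigma(s)=\sigma(sh)+c(h)(s).$$
Then $c(hh')=c(h)+h\,c(h')$, where $S$ acts on $k[S]$ by right translation. The function $c(h)(s)$ is regular on $H\times S$. So $c(H)$ lies in a finite-dimensional $S$-submodule $M\subset k[S]$. This gives the homomorphism.

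Let $P=(M\rtimes S)/H$, with $M$ acting by left multiplication, and let $\theta$ be its classifying map. The morphism $(m,s)\mapsto\sigma(s)+m(1)$ is right $H$-invariant, because
$$\sigma(sh)+(m+s\,c(h))(1)=\sigma(s)+m(1).$$
It descends to a map $P\to T$ that is equivariant for $\mathrm{ev}_1:M\to\mathbb G_a$. Thus $\theta(\mathrm{ev}_1)=e$.

The group $S$ acts on $P$ compatibly with its actions on $Y$ and $M$, so $\theta$ is $S$-equivariant. The translates of $\mathrm{ev}_1$ are the evaluations at points of $S$, and these span $M^*$. The assertion follows. ∎

## 5. The affine group of the plane

Let $Y\subset\mathbb P^5$ be the set of $3\times2$ matrices of rank two, up to scalars. Its complement is the Segre threefold, which has codimension two. Hence $\mathcal O(Y)=k$.

Put $\Gamma=PGL_2$ and $S=PGL_3\times\Gamma$. The group $S$ acts transitively on $Y$ by $(g,h)[X]=[gXh^{-1}]$. Let $X_0=\binom{I_2}{0}$. The orbit map of $[X_0]$ is separable, since $g\mapsto gX_0$ is the restriction of a surjective linear map. The stabilizer consists of the pairs
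$$\left(\begin{bmatrix}g_0&w\\0&1\end{bmatrix},[g_0]\right),\qquad g_0\in GL_2,\quad w\in k^2.$$
Thus $Y=S/\operatorname{Aff}_2$.

If $p>0$, the map $\mathcal O_{\mathbb P^5}\to F_*\mathcal O_{\mathbb P^5}$ splits. On the standard charts, a splitting sends a monomial to its $p$-th root if it is a $p$-th power, and to zero otherwise. Restricting the splitting to $Y$ shows that
$$F\text{ is injective on }H^1(Y,\mathcal O_Y).\tag{5.1}$$

Identify the weights of $\Gamma$ with $\mathbb Z$ so that the positive root is $1$. Put $\nabla(n)=\operatorname{Sym}^{2n}(k^2)\otimes\det^{-n}$. Its weights are $-n,\dots,n$, each with multiplicity one. Let $L(n)\subset\nabla(n)$ be the simple module of highest weight $n$. It is self-dual.

**Lemma 5.1.** *For every $n\ge2$, the space $H^1(Y,\mathcal O_Y)$ contains a $\Gamma$-submodule isomorphic to $L(n)$.*

*Proof.* Taking the column space gives a $\Gamma$-torsor $\varpi:Y\to\operatorname{Gr}(2,3)=\mathbb P^2$. It is the projective frame bundle of the tautological subbundle $\mathcal T$. From the sequence $0\to\mathcal T\to\mathcal O^3\to\mathcal O(1)\to0$, the Chern roots $\xi_1,\xi_2$ of $\mathcal T$ satisfy
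$$(\xi_1-\xi_2)^2=c_1(\mathcal T)^2-4c_2(\mathcal T)=-3.$$

Let $\mathcal L$ be the vector bundle on $\mathbb P^2$ associated with $L(n)$. The weights of $L(n)$ have multiplicity one and form a symmetric set $J\subset\{-n,\dots,n\}$ containing $\pm n$. By the splitting principle, $\mathcal L$ has Chern roots $j(\xi_1-\xi_2)$ for $j\in J$. Thus $c_1(\mathcal L)=0$, and Riemann–Roch gives
$$\chi(\mathbb P^2,\mathcal L)=\sum_{j\in J}\Big(1-\frac32j^2\Big)\le 3-3n^2\le-9.$$
Hence $h^1(\mathbb P^2,\mathcal L)\ge9$.

Since $\varpi^*\mathcal L=L(n)\otimes\mathcal O_Y$, pullback gives a linear map
$$H^1(\mathbb P^2,\mathcal L)\longrightarrow\big(L(n)\otimes H^1(Y,\mathcal O_Y)\big)^\Gamma.\tag{5.2}$$
Suppose an extension $0\to\mathcal L\to\mathcal F\to\mathcal O\to0$ lies in its kernel. Then its pullback to $Y$ splits. Because $\mathcal O(Y)=k$, the $\Gamma$-module $Q=H^0(Y,\varpi^*\mathcal F)$ is an extension of $k$ by $L(n)$. Moreover the evaluation map $Q\otimes\mathcal O_Y\to\varpi^*\mathcal F$ is an equivariant isomorphism. So the original extension is the one associated with $Q$. It follows that the kernel of (5.2) has dimension at most $\dim H^1(\Gamma,L(n))$.

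By (F3), $H^1(\Gamma,L(n))$ is a quotient of $(\nabla(n)/L(n))^\Gamma$. This has dimension at most one, since the zero weight of $\nabla(n)$ has multiplicity one. Therefore (5.2) is nonzero. This gives a nonzero $\Gamma$-map $L(n)^*\to H^1(Y,\mathcal O_Y)$, which is injective by simplicity. ∎

**Theorem 5.2.** *The group $\operatorname{Aff}_2$ has a representation $V$ for which neither $k[V]^{\operatorname{Aff}_2}$ nor $k[V]^{\mathbb G_a^2}$ is finitely generated.*

*Proof.* Put $H=\operatorname{Aff}_2$. Choose distinct integers $n_1,\dots,n_{16}\ge2$, all prime to $p$ if $p>0$. By Lemma 5.1 we can choose a nonzero $e_j$ in a copy of $L(n_j)$ inside $H^1(Y,\mathcal O_Y)$.

Lemma 4.2 applied to $e_j$ gives a representation $M_j$, a cocycle $c_j$ and a classifying map $\theta_j$. The image $E_j$ of $\theta_j$ is the span of $S\cdot e_j$. Since $PGL_3$ commutes with $\Gamma$, the $\Gamma$-module $E_j$ is a sum of copies of $L(n_j)$. In particular the sum $E=\sum_j E_j$ is direct.

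We claim that $E$ is free. Let $p>0$. The map $F$ is $p$-linear, commutes with $\Gamma$, and is injective by (5.1). As $k$ is perfect, $F$ takes simple submodules to simple submodules, and it multiplies weights by $p$. So $F^bE_j$ is a sum of copies of $L(p^bn_j)$. The integers $p^bn_j$ are pairwise distinct. Hence the sum of all the $F^bE_j$ is direct, proving the claim.

Put $M=\bigoplus M_j$ and $G=M\rtimes S$. Embed $H$ in $G$ using the cocycle $(c_1,\dots,c_{16})$. The $M$-torsor $G/H\to Y$ has classifying map $\theta=\sum\theta_j$, with image $E$ and kernel $\bigoplus\ker\theta_j$. By Lemma 4.1, the group
$$M'=\bigoplus_j M_j',\qquad M_j'=(\ker\theta_j)^\perp\ne0,$$
acts trivially on $\mathcal O(G/H)$.

We now argue as in the descent lemma of [LW]. Let $A$ be a $G$-algebra and $v\in A^H$. The map $gH\mapsto gv$ is a morphism from $G/H$ to a finite-dimensional vector space. It is therefore constant on $M'$-orbits, so $M'$ fixes $v$. Thus $A^H\subset A^{M'}$, and $H$ controls $M'$.

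Compose with the natural homomorphism $G\to\prod_j\operatorname{Aff}(M_j)$, and choose a line $U_j\subset M_j'$ for each $j$. By Lemma 3.3 and Proposition 3.2, there is a representation $V$ for which $k[V]^H$ is not finitely generated. Since $k[V]^H=(k[V]^{\mathbb G_a^2})^{GL_2}$, the ring $k[V]^{\mathbb G_a^2}$ is not finitely generated either, by (F1). ∎

Applying Proposition 3.2 again, now with $r=1$ and $N=k^2$, gives the following criterion.

**Corollary 5.3.** *Let $H\to\operatorname{Aff}(W)$ be a homomorphism. If $H$ controls the translations by a two-dimensional linear subspace of $W$, then $H$ is bad.*

## 6. Groups with $u(H)\ge2$

**Theorem 6.1.** *Every group $H$ with $u(H)\ge2$ is bad.*

*Proof.* In Steps 1–4 we assume that $H$ is connected. Put $N=R_u(H)$ and $L=H/N$. We use induction on $\dim N$. Let $Z$ be minimal among the nontrivial closed connected normal subgroups of $H$ contained in $N$.

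**Step 1: $Z$ is a simple module up to isogeny.**

A nontrivial connected unipotent group has a nonzero homomorphism to $\mathbb G_a$. Thus $\operatorname{Hom}(Z,\mathbb G_a)\subset k[Z]$ is a nonzero $H$-module under conjugation. Choose a simple submodule $E$. The group $N$ acts trivially on $E$, so $E^*$ is a simple $L$-module.

Evaluation gives a nonzero $H$-equivariant homomorphism $\psi:Z\to E^*$. Its kernel is finite, by the minimality of $Z$. We claim that $\psi$ is surjective.

Let $U_L$ be the unipotent radical of a Borel subgroup of $L$. Choose a complete $U_L$-stable flag $0=D_0\subset D_1\subset\cdots$ in $E^*$. Let $i$ be minimal such that $\psi(Z)\cap D_i$ is infinite, and let $Z'$ be the identity component of this intersection.

For $g\in U_L$, the group $(g-1)Z'$ is connected and lies in the finite group $\psi(Z)\cap D_{i-1}$. Hence it is zero. So $Z'$ lies in $(E^*)^{U_L}$, which is a line by (F3), and $Z'$ equals that line. The group $\psi(Z)$ then contains the sum of all $L$-translates of the line, which is $E^*$.

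This proves the claim. In particular $\dim E=\dim Z$.

**Step 2: an affine action in which $Z$ acts by a linear space of translations.**

This step is an algebraic form of the Kaloujnine–Krasner embedding. Fix $0\ne a\in E$. Push out the $Z$-torsor $H\to H/Z$ along $a$. The result is trivial by (F4), since $H/Z$ is affine. So there is $f\in k[H]$ with
$$f(zh)=a(z)+f(h)\qquad(z\in Z,\ h\in H).$$
Let $H$ act on $k[H]$ by right translation, and put $c(g)=gf-f$. Then $c(g)\in k[H/Z]$ and $c(gg')=c(g)+g\,c(g')$. The set $c(H)$ spans a finite-dimensional space.

For any finite-dimensional $H$-submodule $W\subset k[H/Z]$ containing $c(H)$, we get a homomorphism
$$\rho:H\to\operatorname{Aff}(W),\qquad \rho(g)=(c(g),\,g|_W).$$
An element $z\in Z$ acts trivially on $W$, and
$$c(z)(h)=a(hzh^{-1})=\langle a,h\,\psi(z)\rangle.\tag{6.1}$$
The linear map sending $v\in E^*$ to the function $h\mapsto\langle a,hv\rangle$ is injective, because $E$ is simple. By Step 1, $\rho(Z)$ is therefore the group of translations by a *linear* subspace of $W$ of dimension $\dim Z$.

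If $\dim Z\ge2$, then $H$ is bad by Corollary 5.3. If $\dim Z=1$ and $\dim N\ge3$, then $H/Z$ is bad by induction, and so is $H$. It remains to treat the case $\dim Z=1$, $\dim N=2$.

**Step 3: an action of $SL_2$ on $W$.**

In this case (6.1) shows that $c(Z)=k\gamma$, where $\gamma\in k[L]$ is the character by which $L$ acts on $E^*$.

The group $H/Z$ is an extension of $L$ by $N/Z\cong\mathbb G_a$, on which $L$ acts by a character $\chi$. By (F4) the extension has a section as a map of varieties. It is therefore classified by an element of $H^2(L,k_\chi)$, which vanishes by (F3). So the extension splits.

Write the elements of $H/Z$ uniquely as $l\,n(s)$, where $l\in L$ and $n:\mathbb G_a\to N/Z$ is an isomorphism. Then $k[H/Z]=k[L]\otimes k[s]$. Right translation by $n(b)$ is the substitution $s\mapsto s+b$. Right translation by an element of $L$ is right translation on $k[L]$ together with a rescaling of $s$.

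By (F4), $n$ lifts to a morphism of varieties $\sigma:\mathbb A^1\to N$. Choose a finite-dimensional $L$-submodule $C\subset k[L]$ and an integer $d\ge0$ such that $c(H)\subset C\otimes k[s]_{\le d}$ and
$$c(\sigma(b))=\sum_{0\le i,j\le d}b^j\,c_{ij}\otimes s^i,\qquad c_{ij}\in C.$$
Put $m=4d+1$. In Step 2 we take the $H$-submodule $W=C\otimes k[s]_{\le m}$.

Identify $k[s]_{\le m}$ with $\operatorname{Sym}^m(k^2)$ by $s^i\mapsto e_1^{m-i}e_2^i$. Letting $SL_2$ act trivially on $C$, we obtain a homomorphism $SL_2\to GL(W)\subset\operatorname{Aff}(W)$. Put
$$x(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \lambda(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}.$$
Then $x(b)$ acts on $W$ as $n(b)$ does, and $\lambda(t)$ acts on $C\otimes s^i$ by $t^{m-2i}$. In $\operatorname{Aff}(W)$ we therefore have
$$g_b(t):=\lambda(t)\,\rho(\sigma(t^{-2}b))\,\lambda(t)^{-1}
=\Big(\sum_{i,j}t^{m-2i-2j}\,b^j\,c_{ij}\otimes s^i,\ x(b)\Big).$$
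All the exponents of $t$ are positive. So $g_b(t)$ extends to $t=0$, with $g_b(0)=(0,x(b))$.

**Step 4: $H$ controls a plane of translations.**

Let $A$ be an $\operatorname{Aff}(W)$-algebra and let $0\ne v\in A^H$. Write $v=\sum_{i\ge i_0}v_i$, where $\lambda(t)v_i=t^iv_i$ and $v_{i_0}\ne0$.

The vector $t^{-i_0}\lambda(t)v$ is polynomial in $t$ and is fixed by $g_b(t)$ for $t\ne0$. Setting $t=0$ shows that $v_{i_0}$ is fixed by every $x(b)$. Thus $v_{i_0}$ is a highest weight vector for $SL_2$, and so $i_0\ge0$.

Consequently, elements of $A^H$ have no components of negative weight. Hence $v\mapsto v_0$ is an algebra homomorphism $A^H\to A$. It is the identity on $A^{\operatorname{Aff}(W)}$.

If $v_0\ne0$, then $i_0=0$. In that case $v_0$ is fixed by a Borel subgroup of $SL_2$, and hence by $SL_2$. Also, $\lambda$ normalizes $\rho(Z)$, the group of translations by $k(\gamma\otimes1)$. So $\rho(Z)$ fixes every $\lambda(t)v$, and therefore fixes $v_0$.

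It follows that $v_0$ is fixed by all $SL_2$-conjugates of $\rho(Z)$. One of them is the group of translations by $k(\gamma\otimes s^m)$. Thus $H$ controls the translations by the plane
$$k(\gamma\otimes1)\oplus k(\gamma\otimes s^m).$$
By Corollary 5.3, $H$ is bad. This completes the connected case.

**Step 5: disconnected groups.**

Choose a representation $V$ of $H^0$ for which $k[V]^{H^0}$ is not finitely generated. Let $V'$ be the induced representation of $H$. It contains $V$ as an $H^0$-direct summand, so $B=k[V']^{H^0}$ is not finitely generated.

The domain $B$ is integral over $B^{H/H^0}=k[V']^H$, and the extension of fraction fields is finite. If $k[V']^H$ were finitely generated, finiteness of integral closure would make $B$ a finite module over it. This is a contradiction, so $H$ is bad. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.1.* Now let $k$ be arbitrary, of characteristic $p$. Put $H'=(H_{\bar k})_{\rm red}$, a smooth group over $\bar k$.

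**Reduction to $H'$.** For a representation $V$ of $H$, put
$$A=k[V]^H\otimes_k\bar k=\bar k[V]^{H_{\bar k}},\qquad B=\bar k[V]^{H'}.$$
We claim that $k[V]^H$ is finitely generated if and only if $B$ is. Finite generation is unaffected by field extension, so it suffices to compare $A$ and $B$. If $p=0$, then $A=B$.

If $p>0$, choose a power $q$ of $p$ such that $\nu^q=0$ for every nilpotent $\nu\in\bar k[H]$. For $f\in B$, the coaction sends $f$ to $f\otimes1$ modulo the nilradical of $\bar k[H]$. Hence $f^q\in A$. We thus have integral extensions
$$\{f^q:f\in B\}\subset A\subset B.$$
The first algebra is finitely generated exactly when $B$ is. The Artin–Tate lemma now proves the claim.

**(2)⇒(1).** By the claim and (F1), it suffices to show that $\bar k[V]^{\mathbb G_a}$ is finitely generated for every representation $V$ of $\mathbb G_a$. This is the theorem of Weitzenböck and Bunnett. For completeness we recall the proof from [Bu].

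The variety $SL_2\times^{\mathbb G_a}V$ is a vector bundle over $SL_2/\mathbb G_a=\mathbb A^2\smallsetminus\{0\}$. It extends to a vector bundle over $\mathbb A^2$, because reflexive sheaves on a smooth surface are locally free. The extended total space is smooth and affine, and the added fibre has codimension two. So $\mathcal O(SL_2\times^{\mathbb G_a}V)$ is a finitely generated $SL_2$-algebra. Its ring of $SL_2$-invariants is $\bar k[V]^{\mathbb G_a}$, which is finitely generated by (F1).

**(1)⇒(2).** Suppose $u(H)\ge2$. By Theorem 6.1, $H'$ has a representation whose invariant ring is not finitely generated. Lift its matrix coefficients to elements $r_{ij}\in\bar k\otimes_k k[H]$. The comultiplication and counit identities
$$\Delta(r_{ij})=\sum_l r_{il}\otimes r_{lj},\qquad \varepsilon(r_{ij})=\delta_{ij}$$
hold modulo nilpotents.

Let $q=1$ if $p=0$, and let $q$ be a sufficiently large power of $p$ otherwise. Then the elements $r_{ij}^q$ satisfy these identities exactly. They also lie in $k'\otimes_k k[H]$ for some finite *separable* extension $k'/k$. So they define a representation $V_1$ of $H_{k'}$.

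The matrices by which $H'(\bar k)$ acts on $V_1\otimes_{k'}\bar k$ are obtained from the original ones by the field automorphism $x\mapsto x^q$ of $\bar k$. Hence the ring of $H'$-invariants of $V_1\otimes_{k'}\bar k$ is not finitely generated.

Let $V$ be $V_1$ regarded as a $k$-vector space. It is a representation of $H$. Since $k'/k$ is separable,
$$V\otimes_k\bar k=V_1\otimes_{k'}(k'\otimes_k\bar k)$$
has $V_1\otimes_{k'}\bar k$ as a direct summand. So $\bar k[V]^{H'}$ is not finitely generated. By the claim, neither is $k[V]^H$. ∎

Corollary 1.2 is the unipotent case of the theorem.

*Proof of Corollary 1.3.* Here $G$ is connected reductive and $P$ is parabolic, so $u(P)=\dim X\ge2$. Choose a representation $V$ of $P$ for which $k[V]^P$ is not finitely generated. Let $\mathcal E$ be the homogeneous bundle associated with $V^*$. Then
$$\bigoplus_{m\ge0}H^0(X,\operatorname{Sym}^m\mathcal E)=\mathcal O(G\times^PV).$$
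The ring of $G$-invariants of this algebra is $k[V]^P$. By (F1), the algebra is not finitely generated. ∎

## References

[BB] F. Bien and A. Borel, *Sous-groupes épimorphiques des groupes linéaires algébriques I*, C. R. Acad. Sci. Paris Sér. I 315 (1992), 649–653.

[Br1] M. Brion, *Anti-affine algebraic groups*, J. Algebra 321 (2009), 934–952.

[Br2] M. Brion, *Epimorphic subgroups of algebraic groups*, arXiv:1605.07769.

[Bu] D. Bunnett, *Weitzenböck's theorem in arbitrary characteristic*, arXiv:2611.34749.

[Fr] G. Freudenburg, *A linear counterexample to the fourteenth problem of Hilbert in dimension eleven*, Proc. Amer. Math. Soc. 135 (2007), 51–57.

[Ha] W. Haboush, *Reductive groups are geometrically reductive*, Ann. of Math. 102 (1975), 67–83.

[Ja] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[LW] J. Liu and Y. Wang, *A klt generalized pair with infinitely generated canonical ring*, arXiv preprint, August 2026.

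[Mu] S. Mukai, *Counterexample to Hilbert's fourteenth problem for the 3-dimensional additive group*, RIMS preprint 1343, 2001.

[N1] M. Nagata, *On the 14-th problem of Hilbert*, Amer. J. Math. 81 (1959), 766–772; see also Proc. ICM 1958, 459–462.

[N2] M. Nagata, *Invariants of a group in an affine ring*, J. Math. Kyoto Univ. 3 (1964), 369–377.

[Po] V. L. Popov, *Hilbert's theorem on invariants*, Dokl. Akad. Nauk SSSR 249 (1979), 551–555.

[Te] J. Tevelev, *Hilbert's 14th problem for $\mathbb G_a\times\mathbb G_a$*, arXiv:2612.09366.

[To] B. Totaro, *Hilbert's 14th problem over finite fields and a conjecture on the cone of curves*, Compos. Math. 144 (2008), 1176–1198.

[We] R. Weitzenböck, *Über die Invarianten von linearen Gruppen*, Acta Math. 58 (1932), 231–293.
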